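\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\jn}{\langle n\rangle}
\newcommand{\tn}[1]{[\![#1]\!]}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Oblique perturbations of 3-D Poiseuille flow]{Nonlinear stability for 3-D plane Poiseuille flow under large oblique perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

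\begin{abstract}
We consider the Navier--Stokes equations near the plane Poiseuille flow in $\mathbb T\times[-1,1]\times\mathbb T$ with non-slip walls. Chen, Ding, Lin and Zhang proved stability for $H^4$ perturbations of size $c_0Re^{-7/4}$. We show that the streamwise average of the perturbation may have size $c_0Re^{-3/2}$, and that the remaining, oblique part may be as large as $c_0Re^{-11/12}$. If only horizontal derivatives are controlled, the second exponent becomes $5/4$, the value predicted by Chapman. The exponents $11/12$ and $5/4$ are optimal in the following sense: for some purely oblique data of a large multiple of these sizes, either the rapid decay estimate for the non-zero modes fails, or the flow develops a linearly unstable streak.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At high Reynolds number $Re=\nu^{-1}$, a linearly stable laminar flow may break down under very small perturbations. The usual explanation of this subcritical transition is that the basin of attraction shrinks as $\nu\to0$. For the plane Poiseuille flow, we show that the admissible size of a perturbation depends strongly on its direction.

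\subsection{Transition threshold problem}

Following \cite{TTRD,BGM}, one fixes a norm and looks for the smallest $\beta$ such that all perturbations of size $\ll\nu^\beta$ are stable. Some known results for 3-D flows in Sobolev spaces are listed below.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Flow & Boundary condition & Threshold & Reference\\ \hline
Couette & none & $\beta\le3/2$, then $\beta\le1$ & \cite{BGM}, \cite{WZ}\\ \hline
Couette & non-slip & $\beta\le1$ & \cite{CWZ}\\ \hline
Kolmogorov & none & $\beta\le7/4$ & \cite{LWZ}\\ \hline
Pipe Poiseuille & non-slip & $\beta=1$ & \cite{CMWZ}\\ \hline
Plane Poiseuille & non-slip & $\beta\le7/4$ & \cite{CDLZ}\\ \hline
\end{tabular}
\end{center}
The last result, due to Chen, Ding, Lin and Zhang, is our starting point. Its exponent agrees with the computations in \cite{LHR}. The formal analysis of Chapman \cite{Cha} gives instead two exponents: $3/2$ for streamwise vortices (rolls) and $5/4$ for oblique waves. The value $3/2$ is conjectured in \cite{CDLZ}.

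\subsection{Main result}

Let $U=1-y^2$. The perturbation $u$ of $Ue_1$ in $\mathbb T\times[-1,1]\times\mathbb T$ solves
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tu-\nu\Delta u+U\pa_xu-2yu_2e_1+u\cdot\na u+\na p=0,\\
&\dv u=0,\qquad u|_{y=\pm1}=0,\qquad u|_{t=0}=u_0.
\end{aligned}\right.
\end{equation}
We write $\bar f$ for the average in $x$, and $f_{\ne}=f-\bar f$. Let $f_k(y)$, $k=(k_1,k_3)$, be the Fourier coefficients in $(x,z)$. We put
\[
\al=\max(|k_1|,1),\qquad \ka=(\al^2+k_3^2)^{1/2},
\]
and denote by $\Lambda$ the multiplier with symbol $\ka$ and by $\mathbb A$ the Stokes operator.

\begin{theorem}\label{thm1}
There exist $\nu_0,c_0,\ve,C>0$ with the following property. Let $0<\nu\le\nu_0$, and let $u_0\in H^1_0\cap H^4$ be divergence free with
\[
\eta_0:=\|\bar u_0\|_{H^4}\le c_0\nu^{\frac32},\qquad \eta:=\|u_{0,\ne}\|_{H^4}\le c_0\nu^{\frac{11}{12}}.
\]
Then the solution of \eqref{NS} is global, $\|u(t)\|_{L^\infty}\le C\nu^{1/2}e^{-\nu t}$, and the following hold.
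\begin{itemize}
\item[(1)] Bounds for the streak and the rolls:
\begin{equation}\label{main1}
\begin{aligned}
\|\bar u_1(t)\|_{L^2}&\le Ce^{-\nu t}\big(\nu^{-1}\eta_0+\nu^{-\frac43}\eta^2\big),\\
\|(\bar u_2,\bar u_3)(t)\|_{L^2}&\le Ce^{-\nu t}\big(\eta_0+\nu^{-\frac{13}{24}}\eta^2\big).
\end{aligned}
\end{equation}
\item[(2)] Enhanced dissipation and inviscid damping: with $\lambda=\ve\nu^{1/2}$,
\begin{equation}\label{main2}
\|e^{\lambda t}\Lambda^2u_{\ne}\|_{L^\infty L^2}+\nu^{\frac16}\|e^{\lambda t}\Lambda^2u_{\ne}\|_{L^2L^2}+\|e^{\lambda t}\Lambda^2\na u_{2,\ne}\|_{L^2L^2}\le C\eta.
\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
Let $0\le r\le1$, and let $u_0$ be divergence free and tangent to the walls. Global existence and \eqref{main1}--\eqref{main2} remain true, under the same smallness conditions, if
\[
\eta_0:=\|\Lambda^3\bar u_0\|_{L^2},\qquad \eta:=\nu^{\frac{r-1}3}\|\mathbb A^{\frac r2}\Lambda^3u_{0,\ne}\|_{L^2}.
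\]
Thus the oblique part may satisfy $\|\mathbb A^{r/2}\Lambda^3u_{0,\ne}\|_{L^2}\le c_0\nu^{\frac54-\frac r3}$.
\end{theorem}

The estimate \eqref{main2} is part of the bound $E_3\le C\nu^{1/3}\eta\le C\nu^{5/4}$ for the functional $E_3$ defined in \eqref{E} below. The next theorem describes what happens when $c_0$ is replaced by a large constant.

\begin{theorem}\label{thm3}
There are two families of smooth divergence free data $u_0^\nu$, vanishing near the walls and with $\bar u_0^\nu=0$, which satisfy respectively
\[
\|u_0^\nu\|_{H^j}\le C_j\nu^{\frac{11}{12}}\quad(j\ge0),\qquad
\|\mathbb A^{\frac r2}\Lambda^3u_0^\nu\|_{L^2}\le C\nu^{\frac54-\frac r3}\quad(0\le r\le1),
\]
and have the following property. For every $C_*$ and all sufficiently small $\nu$, if the solution is global and $E_3\le C_*\nu^{5/4}$, then at some time $t$ the Navier--Stokes operator linearized around the streak $(U+\bar u_1(t),0,0)$ has an eigenvalue with real part at least $\nu^{1/2}$.
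\end{theorem}

Some remarks are in order.
\begin{itemize}
\item[1.] Theorem \ref{thm1} contains the bound $\beta\le3/2$. It shows that only the zero mode needs to be this small. For smooth data with zero average the threshold is at most $11/12$, which is below $1$.
\item[2.] Theorem \ref{thm2} with $r=0$ gives the stability half of both predictions of \cite{Cha}. For data with bounded horizontal wave numbers its norm is the energy norm. We do not know whether $\Lambda^3$ can be removed.
\item[3.] Under the assumptions of Theorems \ref{thm1} and \ref{thm2}, the leading part of the streak is linearly stable at every time; see Remark \ref{rk:frozen}. So Theorem \ref{thm3} shows that the exponents are optimal for rapid convergence to a stable streak. It does not show that the solution moves to a distance of order one from the laminar flow, and we do not prove this.
\end{itemize}

\subsection{Ideas and sketch of the proof}

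\subsubsection{Reformulation of the nonlinear system}
We write $u=Se_1+b+w$, where $w=u_{\ne}$ and $S$ is the streak created by lift-up:
\begin{equation}\label{eqS}
(\pa_t-\nu\Delta)S=2yb_2-b\cdot\na S,\qquad S|_{y=\pm1}=0,\qquad S|_{t=0}=0.
\end{equation}
Here $b=\bar u-Se_1$. With $v=b+w$, $V=U+S$ and $f=-(v\cdot\na v)_{\ne}$, we have
\begin{gather}
(\pa_t-\nu\Delta)b+\na\bar p=-\overline{v\cdot\na v},\label{eqb}\\
(\pa_t-\nu\Delta+V\pa_x)w+(w\cdot\na V)e_1+\na p_{\ne}=f,\qquad\dv w=0,\qquad w|_{y=\pm1}=0.\label{eqw}
\end{gather}
The exponents can be guessed as follows. A smooth wave of size $\eta$ lives for a time $\nu^{-1/3}$ away from the centerline. Its Reynolds stress creates rolls of size $\nu^{-1/3}\eta^2$, and these create a streak of size $\nu^{-4/3}\eta^2$. The critical size of the streak is $\nu^{1/2}$, which gives $\eta=\nu^{11/12}$. A rough wave can first gain a factor $\nu^{-1/3}$ by the Orr mechanism. The chain wave--roll--streak is the oblique route considered in \cite{Cha}.

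\subsubsection{Space-time estimates}
The main task is to solve \eqref{eqw} when $S$ has size $\ve\nu^{1/2}$. Two terms are then not perturbative. The first is $S\pa_xw$ at large $k_1$; we remove it by localizing in $z$. The second is the feedback of $w_3$ on $w_2$. For the Couette flow it is removed in \cite{WZ,CWZ} by the unknown $w_2+(V_z/V_y)w_3$, which here would be singular at the critical point. We use instead $w_2-\frac12S_z\zeta$, with $S$ smoothed, where $\zeta$ solves a transport-diffusion equation forced by $w_2$. The bound for $\zeta$ reflects vorticity depletion \cite{WZZ}. It follows by combining $\zeta$ with $\Delta w_2$, in the spirit of \cite{LWZ}. The walls are treated as in \cite{CLWZ,CDLZ}, by splitting off an Airy corrector from a Navier-slip problem.

\subsubsection{Energy functional and notations}
We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the $L^2$ and $L^\infty$ norms in $y$. For a norm $X$ in $y$, possibly depending on $k$, let
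\[
\|f\|_{X,s}^2=\sum_k\ka^{2s}\|f_k\|_X^2,\qquad \tn f_{X,s}^2=\int\|f(t)\|_{X,s}^2\,dt.
\]
We omit $X$ when $X=L^2$. For a vector field put $\tilde f_k=(\al f_{1,k}/\ka,f_{2,k},f_{3,k})$. Let $A$ be the multiplier
\[
A_k=1+\ka^{-1}(\al/\nu)^{1/3}\quad(k_1\ne0),\qquad A_k=\min(\ka^{1/3},\nu^{-1/12})\quad(k_1=0).
\]
With $\mathcal E(f)=\sup_t\|A^{-1}\tilde f\|_3+\nu^{1/2}\tn{A^{-1}\na\tilde f}_3+\nu^{1/2}\tn{\tilde f}_{11/3}$, we define
\begin{equation}\label{E}
\begin{gathered}
E_1=\sup_te^{\nu t}\|(-\Delta)^{\frac34}S\|_{8/3},\qquad E_2=\mathcal E(e^{\nu t}b),\\
E_3=\mathcal E(e^{\lambda t}w)+\nu^{\frac13}\tn{e^{\lambda t}\na w_2}_2 .
\end{gathered}
\end{equation}
Functions of $\Delta$ refer to Dirichlet conditions. The viscosity is always small. Constants in $\ls$ do not depend on $\nu$, $k$, $\ve$ or the time interval.

\section{Resolvent estimates with Navier-slip boundary condition}\label{sec2}

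In this section and the next, $\ka\ge\al\ge1$ are fixed, $\na=(\pa_y,\ka)$ and $\Delta=\pa_y^2-\ka^2$. The space $H^{-1}$ is dual to $H^1_0$ with the norm $\|\na\cdot\|$. We often use $\|f\|_\infty\ls\ka^{-1/2}\|\na f\|$ and $\|f\|_{H^{-1}}\ls\ka^{-1/2}\|f\|_{L^1}$. Set
\begin{gather*}
\mu=(\nu/\al)^{\frac14},\qquad d=(\nu/\al)^{\frac13},\qquad\Gamma=\al d=\nu d^{-2},\\
\rho=|y|+\mu,\qquad\gamma=\Gamma\rho^{\frac23},\qquad\varpi=(y^2+\ka^{-2})^{\frac12}.
\end{gather*}
Then $A=1+(\ka d)^{-1}$, $\gamma\ge(\nu\al)^{1/2}$, $\gamma^3\ge\nu\al^2y^2$ and $\|\gamma^{-1/2}\|\ls\Gamma^{-1/2}$. On $H^1_0$ we use the norms
\begin{align*}
\|q\|_Y^2&=\nu\|\na q\|^2+\|\gamma^{\frac12}q\|^2,&
\|q\|_{X_0}^2&=\|q\|_Y^2+\al\ka\|y\varpi^{-\frac12}q\|_{H^{-1}}^2,\\
\|\varphi\|_Z^2&=\al\ka\|\varpi^{\frac12}\na\varphi\|^2,&
\|q\|_{X_1}^2&=\|q\|_{X_0}^2+\al\|q\|_{H^{-1}}^2,
\end{align*}
and their duals $Y^*,X_0^*,X_1^*$. Since $|\varpi'|\le1\le\ka\varpi$, we have
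\begin{equation}\label{elem}
\|y\varphi\|_{X_0^*}\ls(\al\ka)^{-1}\|\varphi\|_Z,\qquad\al^{\frac12}\|\na\varphi\|\le\|\varphi\|_Z,\qquad\|\Delta^{-1}q\|_Z\ls\|q\|_{X_1}.
\end{equation}
For the last inequality, test $q=\Delta\psi$ with $\varpi\psi=(y^2\varpi^{-1}+\ka^{-2}\varpi^{-1})\psi$. This gives
\[
\|\varpi^{\frac12}\na\psi\|^2\ls\|y\varpi^{-\frac12}q\|_{H^{-1}}\|\varpi^{\frac12}\na\psi\|+\ka^{-1}\|\na\psi\|^2.
\]

For $c\in\mathbb R$ let $H=i\al(U-c)-\nu\Delta$. We take one estimate from \cite[Proposition 2.5]{CDLZ}: if $q,F\in H^1_0$ and $\psi=\Delta^{-1}q$, then
\begin{equation}\label{source}
Hq+2i\al\psi=F\quad\Longrightarrow\quad\al\|\na\psi\|\ls\|\na F\|.
\end{equation}
It is stated there with an additional term $-\epsilon(\nu\al)^{1/2}q$ in the equation. That term can be moved to the right side, because $\nu\|\na q\|^2\le\|\na F\|\|\na\psi\|$.

\begin{proposition}\label{res}
For $j\in\{0,1\}$, $c\in\mathbb R$ and $q\in H^1_0$,
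\[
\|q\|_{X_j}\ls\|Hq+2ij\al\Delta^{-1}q\|_{X_j^*}.
\]
\end{proposition}

\begin{proof}
Let $m_c=|1-c|^{1/2}+\mu$, $\gamma_c=\Gamma m_c^{2/3}\le\al m_c^2$ and $\|q\|_{Y_c}^2=\|q\|_Y^2+\gamma_c\|q\|^2$. Note that
\begin{equation}\label{gam}
\gamma\ls\gamma_c\ \text{ if }|y|\le2m_c,\qquad\gamma\ls\al y^2\ls\al|U-c|\ \text{ if }|y|\ge2m_c.
\end{equation}

\textbf{Step 1.} We show that $\|q\|_{Y_c}\ls\|Hq\|_{Y_c^*}$. Put $P=\|Hq\|_{Y_c^*}\|q\|_{Y_c}$. Testing with $q$ gives $\nu\|\na q\|^2\le P$. The set $I_c=\{\al|U-c|\le\gamma_c\}$ lies in $\{|y|\le2m_c\}$ and has measure $\ls\gamma_c/(\al m_c)=(\nu/\gamma_c)^{1/2}$. Hence
\[
\gamma_c\|q\|_{L^2(I_c)}^2\ls(\nu\gamma_c)^{\frac12}\|q\|\|q'\|\le P^{\frac12}\|q\|_{Y_c}.
\]
Let $\chi=\al(U-c)/\gamma_c$ on $I_c$ and $\chi=\operatorname{sgn}(U-c)$ elsewhere. Then $\nu|\chi'|^2\ls\gamma_c$. The imaginary part of $\langle Hq,\chi q\rangle$ gives $\int_{y\notin I_c}\al|U-c||q|^2\ls P+P^{1/2}\|q\|_{Y_c}$. The claim follows from \eqref{gam}.

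\textbf{Step 2.} For $h\in H^1_0$ put $[h]=\ka^{-1/2}\|\varpi^{-1/2}\na h\|+m_c^{-1/2}|h(0)|$. We show that
\begin{equation}\label{passive}
\|H^{-1}(F+h)\|_{X_0}\ls\|F\|_{X_0^*}+\al^{-\frac12}[h].
\end{equation}
Treating $|y|\le\ka^{-1}$ and $|y|\ge\ka^{-1}$ separately, we find $|h(y)|^2\ls(|y|+m_c)[h]^2$. Let $\mathfrak m=i\al(U-c)+\gamma_c+\nu\ka^2$ and $q_0=h/\mathfrak m$. By \eqref{gam} and direct integration,
\[
\gamma+\nu\ka^2\ls|\mathfrak m|,\qquad\int\frac{(\gamma+\gamma_c+\nu\ka^2)(|y|+m_c)}{|\mathfrak m|^2}\,dy\ls\al^{-1}.
\]
Moreover $\nu|\mathfrak m'|^2\ls\gamma^3\ls\gamma|\mathfrak m|^2$ and $\nu\al\ka\varpi\le\gamma^2+(\nu\ka^2)^{1/2}\gamma^{3/2}\ls|\mathfrak m|^2$. These bounds give $\|q_0\|_{Y_c}\ls\al^{-1/2}[h]$. Since $h-Hq_0=\gamma_cq_0+\nu q_0''$, we get from Step 1
\begin{equation}\label{step2}
\|h-Hq_0\|_{Y_c^*}+\|H^{-1}h\|_{Y_c}\ls\al^{-\frac12}[h].
\end{equation}
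For $g\in H^1_0$ we have $[y\varpi^{-1/2}g]\ls\ka^{-1/2}\|\na g\|$. The adjoint of $H$ is its complex conjugate. So Step 1 and the dual of \eqref{step2} show that $H^{-1}:Y_c^*\to X_0$ is bounded.

It remains to bound $q_0$ in $X_0$. Write $\mathfrak m=i\al(\tau^2-y^2)$ with $\tau\notin\mathbb R$, and let $G=\varpi^{-1/2}h\bar g$, extended by zero. Then
\[
|\langle y\varpi^{-\frac12}q_0,g\rangle|\le\frac1{2\al}\sum_\pm\Big|\int\frac{G\,dy}{y\pm\tau}\Big|\ls\frac{\|\hat G\|_{L^1}}\al\ls\frac{\|\na G\|}{\al\ka^{1/2}}\ls\frac{[h]\|\na g\|}{\al\ka^{1/2}}.
\]
Every element of $X_0^*$ is the sum of an element of $Y^*$ and a function $y\varpi^{-1/2}g$, with the corresponding norms. This proves \eqref{passive}, and with it the case $j=0$.

\textbf{Step 3.} Let $Hq+2i\al\psi=F$. Split $F=F_0+h_0$ with $\|F_0\|_{X_0^*}+\al^{-1/2}\|\na h_0\|\ls\|F\|_{X_1^*}$, and put $h=h_0-2i\al\psi$. We claim that
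\begin{equation}\label{depl}
\al^{-\frac12}[h]\ls\|F\|_{X_1^*}+\al^{\frac12}\|\na\psi\|+\nu^{\frac12}\|\na q\|.
\end{equation}
Only $h(0)$ needs attention, and only when $\ka m_c<1$. Let $\chi$ be a bump of height one supported in $\{|y|<m_c\}$. Then $\|\chi\|_{X_0}\ls(\al m_c^3)^{1/2}$ and $\|\na((U-c)\chi)\|\ls m_c^{3/2}$. Hence $\langle h,\chi\rangle=\langle Hq-F_0,\chi\rangle$ is bounded by $(\al m_c^3)^{1/2}$ times the right side of \eqref{depl}. As $m_c|h(0)|\ls|\langle h,\chi\rangle|+m_c^{3/2}\|h'\|$, the claim follows.

By \eqref{passive}, \eqref{depl} and $\nu\|\na q\|^2=\mathrm{Re}\langle F,q\rangle$, we obtain
\[
\|q\|_{X_1}\ls\|F\|_{X_1^*}+\al^{\frac12}\|\na\psi\|.
\]
For $F\in H^1_0$, this and \eqref{source} give $\|q\|_{X_1}\ls\al^{-1/2}\|\na F\|$. The dual statement is $\al^{1/2}\|\na\psi\|\ls\|F\|_{X_1^*}$, which completes the proof.
\end{proof}

\section{Boundary correctors}

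Let $\mathbf A_0(z)=e^{i\pi/6}\int_z^\infty\mathrm{Ai}(e^{i\pi/6}t)\,dt$. For $\mathrm{Im}\,z\le0$ this function has no zeros \cite{Rom}, and for some $c_1>0$,
\begin{equation}\label{airy}
|\mathbf A_0'(z)/\mathbf A_0(z)|\ls1+|z|^{\frac12},\qquad\mathrm{Re}\,\big(\mathbf A_0'(z)/\mathbf A_0(z)\big)\le-c_1(1+|z|^{\frac12});
\end{equation}
see \cite[Section 8]{CLWZ} and \cite[Appendix C]{CWuZ}. We write $\ell=1-|y|$.

\begin{lemma}\label{BL}
Let $\mathrm{Im}\,\tau\le0$ and $\varphi\in H^3\cap H^2_0$. There is a function $q^b$, supported in $\{\ell\le1/2\}$, such that $q=\Delta\varphi-q^b\in H^1_0$ and, with $\varphi^b=\Delta^{-1}q^b$,
\begin{gather}
\al^{\frac12}d^{\frac14}\|\ell^{\frac12}q^b\|+\al^{\frac12}d^{-\frac14}\|\na\varphi^b\|+\|\varphi^b\|_Z\ls\|q\|_{X_1},\label{BL1}\\
\|(i\tau+i\al U-\nu\Delta)q^b\|_{Y^*}+\al\|\gamma^{-\frac12}\varphi^b\|\ls d^{\frac14}\|q\|_{X_1}.\label{BL2}
\end{gather}
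It is a linear function of $\Delta\varphi(\pm1)$, with coefficients bounded and holomorphic in $\tau$.
\end{lemma}

\begin{proof}
Put $L=(2\al/\nu)^{1/3}$, $z=(\tau-i\nu\ka^2)/(\nu L^2)$ and $\varsigma=L(1+|z|)^{1/2}\gtrsim\ka A$. Let $\omega(\ell)=\mathbf A_0(z+L\ell)/\mathbf A_0(z)$ and $W=-\omega'$. Then $(i\tau+2i\al\ell+\nu\ka^2-\nu\pa_\ell^2)W=0$. By \eqref{airy}, for some $c_2>0$,
\[
|\omega|\le e^{-c_2\varsigma\ell},\qquad|W|\ls\varsigma e^{-c_2\varsigma\ell},\qquad|W(0)|\gtrsim\varsigma,\qquad\Big|\int_0^\infty e^{-\ka\ell}W\Big|\ge1-\frac\ka{\ka+c_2\varsigma}\gtrsim1.
\]
Near $y=\pm1$ set $q^b=B_\pm\chi(\ell)W(\ell)$. Here $\chi$ is a cutoff equal to one on $[0,1/4]$, and $B_\pm=\Delta\varphi(\pm1)/W(0)$. Let $B=|B_+|+|B_-|$.

The normal derivatives of $\Delta^{-1}(\chi W)$ at the near and the far wall are the integrals of $\chi W$ against
\[
\frac{\sinh\ka(2-\ell)}{\sinh2\ka}=e^{-\ka\ell}+O(\ell)\qquad\text{and}\qquad\frac{\sinh\ka\ell}{\sinh2\ka}=O(\ell).
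\]
As $\varsigma$ is large, $B\ls\sum_\pm|\pa_y\varphi^b(\pm1)|=\sum_\pm|\psi'(\pm1)|$, where $\psi=\Delta^{-1}q$. In $L^2(\ell\le1/2)$, by \eqref{elem}, $\na\psi$ and $\psi''$ are bounded by $(\al\ka)^{-1/2}\|q\|_{X_1}$ and $(\Gamma^{-1/2}+(\ka/\al)^{1/2})\|q\|_{X_1}$. The trace inequality gives
\[
B\ls\al^{-\frac12}A^{\frac14}\|q\|_{X_1}.
\]
The pointwise bound for $W$ yields
\[
\|\ell^{\frac12}q^b\|\ls B,\qquad\|\na\varphi^b\|\ls\|\ell^{\frac12}q^b\|_{L^1}\ls\varsigma^{-\frac12}B,\qquad\|\varphi^b\|_\infty\ls\|\ell q^b\|_{L^1}\ls dB.
\]
Since $U=2\ell-\ell^2$, the first function in \eqref{BL2} equals $-i\al\ell^2q^b-\nu B_\pm[\pa_\ell^2,\chi]W$. So the left side of \eqref{BL2} is $\ls(\al\Gamma^{-1/2}d+\nu^{1/2})B\ls\Gamma^{1/2}B$. We conclude using $A\ls d^{-1}\le\ka A$.
\end{proof}

\section{Space-time estimates for the linearized NS system}\label{sec4}

We study \eqref{eqw} for a given real function $S(t,y,z)$ vanishing on the walls. Let $\Pi$ be the spectral projection of $-\Delta_{y,z}$ onto $[0,\nu^{-1/2}]$. We assume that on $[0,T]$
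\begin{gather}
\|(-\Delta)^{\frac34}S\|_{8/3}+\nu^{-\frac34}\|\Pi(\pa_t-\nu\Delta)S\|_{8/3}\le\ve\nu^{\frac12},\label{H1}\\
\|S\|_{L^\infty,3}\le\ve\nu^{\frac23}e^{\lambda t}.\label{H2}
\end{gather}

\begin{theorem}\label{lin}
Let $\ve$ be small enough, $0\le\lambda\le\ve\nu^{1/2}$, and assume \eqref{H1}--\eqref{H2}. Let $w$ solve \eqref{eqw} with $\bar w=0$ and $w(0)=w'+w''$. Here $w',w''$ are divergence free and tangent to the walls, and $w''\in H^1_0$. Then on $[0,T]$
\[
E_3\ls\|w'\|_3+\nu^{\frac13}\|\na w''\|_3+\tn{e^{\lambda t}\tilde f}_{Y_\Gamma^*,3},\qquad\text{where }\ \|g\|_{Y_\Gamma}^2=\nu\|\na g\|^2+\Gamma\|g\|^2\ \text{ on }H^1_0.
\]
If $w''=0$, then \eqref{H2} is not needed.
\end{theorem}

We may fix $k_1=\al\ge1$. For $t>T$ we set $f=0$, continue $S$ by the heat equation, and cut it off over a time $\nu^{-1}$. This preserves \eqref{H1}--\eqref{H2} up to a constant. By approximation, we may take $S$, $f$ and the data smooth. When $S=0$, the non-zero modes of \eqref{eqw} and of $\pa_t+U\pa_x-\nu\Delta$ decay like $e^{-c_*\nu^{1/2}t}$ for some absolute $c_*>0$ \cite[Theorems 4.1 and 4.2]{CDLZ}. Hence all norms below are finite on $(0,\infty)$, and small terms can be absorbed.

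We replace $w,f$ by $e^{\lambda t}w,e^{\lambda t}f$ and put
\[
D=\pa_t+i\al V-\nu\Delta-\lambda,\qquad\T=\Lambda^{-2}\pa_z,\qquad\phi=w_2,\qquad\sigma=w_3-\T\phi_y.
\]
Then $|\tilde w_k|\sim|\sigma_k|+\ka^{-1}|\na\phi_k|$, and $\phi=\phi_y=\sigma=0$ on the walls. Eliminating the pressure gives
\begin{align}
(D\Delta+2i\al)\phi&=2i\al\pa_y(S_z\sigma)+\B_2\phi+F,\label{eqphi}\\
\M\sigma:=D\sigma+2i\al\T(S_z\sigma)&=2i\al y\T\phi-\B_1\phi+h.\label{eqsig}
\end{align}
Here $F=-\Lambda^2f_2-\pa_y(i\al f_1+\pa_zf_3)$, $h=f_3+\T(i\al f_1+\pa_zf_3)$, and
\begin{align*}
\B_1\phi&=i\al[S,\T]\phi_y+i\al\T(2S_z\T\phi_y+S_y\phi),\\
\B_2\phi&=i\al\big(2\pa_y(S_z\T\phi_y)+(S_{yy}-S_{zz})\phi-2S_z\phi_z\big).
\end{align*}

\subsection{Multiplication by the streak}

Let $S_n$ be the Fourier coefficients in $z$, $\jn=(1+n^2)^{1/2}$, and
\[
\epsilon_n(t)=\jn^{-\frac12}\big(\|(-\Delta)^{\frac34}S_n\|+\nu^{-\frac34}\|\Pi(\pa_t-\nu\Delta)S_n\|\big).
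\]
Then $\|\jn^{19/6}\epsilon_n\|_{\ell^2}\ls\ve\nu^{1/2}$. Both $S$ and $\Pi S$ satisfy
\begin{equation}\label{Sn}
\|\na S_n\|\ls\epsilon_n,\qquad|S_n|\ls\epsilon_n\min(\jn^{-\frac12},\ell^{\frac12}),\qquad|S_n(y)-S_n(0)|\ls\epsilon_n|y|^{\frac12}.
\end{equation}
Multiplication by $S_ne^{inz}$ sends the mode $k'$ to $k=k'+(0,n)$. We have $\ka\le2\ka_*$, where $\ka_*=\max(\jn,\ka')$. Suppose that this interaction contributes at most $\mathfrak b\,\epsilon_na_{k'}$ to the weighted norm of the mode $k$, with
\begin{equation}\label{conv}
\mathfrak b\ls\jn^2\ka'^{\,s}\ \text{ if }\jn\le\ka',\qquad\mathfrak b\ls\jn^{\frac{19}6}\ka'^{\,s-1}\ \text{ if }\jn>\ka'.
\end{equation}
By Young's inequality the total contribution is then $\ls\ve\nu^{1/2}\|\ka'^{\,s}a_{k'}\|_{\ell^2}$. We call $\mathfrak b$ the kernel of the term.

\begin{lemma}\label{prod}
For $2\le s\le11/3$, the following hold for $S$ and for $\Pi S$:
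\begin{gather}
\al\|S_zg\|_{s-1}+\al\|[\Lambda^s,S]g\|_0+\al\|[\T,S]\Lambda g\|_s\ls\ve\nu^{\frac12}\|g\|_s,\label{pa}\\
\|\B_1g\|_3+\|(\B_2g,\al\na S\cdot\na g,\al g\Delta S)\|_{H^{-1},2}\ls\ve(\nu\al)^{\frac12}\|\na g\|_2,\label{pb}\\
\al\|\na(S_zg)\|_2+\al\|\pa_y(Sg)\|_2\ls\ve\nu^{\frac12}\|\na g\|_3.\label{pc}
\end{gather}
\end{lemma}

\begin{proof}
The symbol of $\T$ satisfies $|\T_k-\T_{k'}|\le|n|/(\ka\ka')$. So the kernels in \eqref{pa} are $\ls\al\jn^{1/2}\ka_*^{s-1}$.

For \eqref{pb}, write $S_{yy}g=\pa_y(S_yg)-S_yg_y$. We use $\|S_n'g_{k'}\|\ls\epsilon_n\al^{-1/2}\|\na g_{k'}\|$ and the same bound for $\|S_n'\pa_yg_{k'}\|_{H^{-1}}$. In the other terms we put $S_n$ in $L^\infty$. All kernels are $\ls\al^{1/2}\jn^{1/2}\ka_*^2$.

Finally,
\begin{equation}\label{Kn}
\|\na(nS_ng_{k'})\|\ls\epsilon_n\big(|n|^{\frac12}\|\na g_{k'}\|+|n|\|g_{k'}\|_\infty\big),
\end{equation}
so the kernels in \eqref{pc} are $\ls\al\jn\ka_*^2$. Since $\al\le\ka'$, \eqref{conv} applies in each case.
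\end{proof}

\subsection{Space-time estimates with Navier-slip boundary condition}

\begin{proposition}\label{slip}
Let $\mathcal L_0=\M$ and $\mathcal L_1=D+2i\al\Delta^{-1}$. If $q=0$ on the walls and $2\le s\le11/3$, then
\[
\sup_t\|q\|_s+\tn q_{X_j,s}\ls\|q(0)\|_s+\tn{\mathcal L_jq}_{X_j^*,s},\qquad j=0,1.
\]
For $s=4$ the same holds with $\nu^{1/6}\tn q_3$ added on the right.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first work on $t\in\mathbb R$, with $S=0$ for $t<0$. Let
\[
L=\pa_t+i\al U-\nu\Delta+2ij\al\Delta^{-1},\qquad g(t,z)=\sum_{|n|\le\al}S_n(t,0)e^{inz}.
\]
We claim that
\begin{equation}\label{dop}
\tn q_{X_j,s}\ls\tn{(L+i\al g)q}_{X_j^*,s}.
\end{equation}
For $g=0$ this follows from Proposition \ref{res} and Plancherel's theorem. Multiplying $q$ by a phase, we get it for every real $g$ that depends only on $t$.

Let $M$ be large, $J=\lfloor\al/M\rfloor$ and $\chi_P(z)=(2J+1)^{-1/2}\sum_{|l|\le J}e^{il(z-P)}$. We have
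\[
(L+i\al g(t,P))\chi_Pq=\chi_P(L+i\al g)q+[L,\chi_P]q+i\al(g(t,P)-g)\chi_Pq.
\]
We apply the known estimate for each $P$ and take the mean square over $P\in\mathbb T$. Different values of $l$ are then orthogonal. Shifting $k_3$ by at most $2\al$ changes all our norms by bounded factors. So $\chi_Pq$ and the first term on the right give the two sides of \eqref{dop}.

For $|k_3-k_3'|\le J$, the operators $L$ at the two frequencies differ by
\[
(\ka^2-\ka'^2)(\nu+2ij\al\Delta_k^{-1}\Delta_{k'}^{-1}),
\]
whose norm from $X_j$ to $X_j^*$ is $\ls M^{-1}$. This bounds the second term.

In the third term, $(g(P)-g)\chi_P=\sum_ng_ne^{inP}(1-e^{in(z-P)})\chi_P$. The Fourier coefficients of $(1-e^{inz})\chi_0$ have $\ell^2$ norm $\ls(M|n|/\al)^{1/2}$. Since $\gamma\ge(\nu\al)^{1/2}$, this term contributes
\[
\ls\sup_t\sum_n\al|g_n|(M|n|/\al)^{\frac12}(\nu\al)^{-\frac12}\,\tn q_{X_j,s}\ls M^{\frac12}\ve\tn q_{X_j,s}.
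\]
Choosing first $M$ and then $\ve$, we obtain \eqref{dop}.

\textbf{Step 2.} Extend the given $q$ to $t<0$ by solving $Lq=-2\nu\Delta q$ backward from $q(0)$. The energy identity gives $2\nu\int_{-\infty}^0\|\na q\|_s^2\le\|q(0)\|_s^2$. So the half line $t<0$ contributes $\ls\|q(0)\|_s$ to the right side of \eqref{dop}.

For $t>0$ we must absorb $\lambda q$, $\al\T(S_zq)$ and $\al(S-g)q$. The first two are $\ls\ve\|q\|_{Y,s}$ in $Y^*$, by \eqref{pa}. For the last, \eqref{Sn} and $\nu^{1/2}\al|y|^{1/2}\le\gamma^{3/4}(\nu\al^2)^{1/4}$ give
\[
\al|(S-g)_n|\ls\nu^{-\frac12}\epsilon_n(\gamma+\nu\al^2),\qquad|(S-g)_n|\ls\jn^{-\frac12}\epsilon_n.
\]
We use the first bound if $\jn\le\ka'$ and the second otherwise, and apply \eqref{conv}. This proves the bound for $\tn q_{X_j,s}$. The bound for $\sup_t\|q\|_s$ follows from the energy identity. In it, $i\al Sq$ contributes only through $[\Lambda^s,S]$, since $S$ is real.

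If $s=4$, only the interactions with $\jn>\ka'$ change. For these we use $\gamma+\nu\ka^2\gtrsim(\nu\ka)^{2/3}$. Their $Y^*$ norm then has kernel $\ls\nu^{-1/3}\al\jn^{19/6}$, acting on $\|q_{k'}\|$. This gives the additional term.
\end{proof}

\subsection{Space-time estimates with non-slip boundary condition}

\begin{proposition}\label{noslip}
Let $(D\Delta+2i\al)\varphi=G$ with $\varphi(t)\in H^2_0$. Let $\M\zeta=2i\al\T\varphi$ with zero initial and boundary values. Then
\[
\tn\varphi_{Z,2}+\tn\zeta_{Y,3}\ls\|\Delta\varphi(0)\|_2+\tn G_{X_0^*,2}.
\]
\end{proposition}

\begin{proof}
Extend $\varphi$ by zero and apply Lemma \ref{BL} to its Fourier transform in $t$. By the Paley--Wiener theorem, $q^b=0$ for $t<0$. So $q=\Delta\varphi-q^b$ satisfies
\[
\mathcal L_1q=G-Dq^b-2i\al\varphi^b,\qquad q(0)=\Delta\varphi(0),\qquad q|_{y=\pm1}=0.
\]
We have $\|\lambda q^b\|_{Y^*}\le\ve\|\na\varphi^b\|$. On the support of $q^b$ we have $\gamma+\nu\ka^2\sim\nu(\ka A)^2$, and $\ka A\ge\al^{3/4}d^{-1/4}$. Hence, by \eqref{Sn},
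\[
\al\|S_nq^b_{k'}\|_{Y^*}\ls\nu^{-\frac12}\epsilon_n\,\al^{\frac12}d^{\frac14}\|\ell^{\frac12}q^b_{k'}\|.
\]
Together with \eqref{BL1}--\eqref{BL2}, this shows that $\tn{Dq^b+2i\al\varphi^b}_{Y^*,2}\ls(\ve+d^{1/4})\tn q_{X_1,2}$. Proposition \ref{slip} now bounds $\tn q_{X_1,2}$, and \eqref{elem}, \eqref{BL1} bound $\tn\varphi_{Z,2}$.

For $\zeta$ we use the cancellation of $\Delta^{-1}q$ in
\[
\M(\zeta+\T q)=\T\mathcal L_1q+2i\al\T\varphi^b+i\al[S,\T]q+2i\al\T(S_z\T q).
\]
The right side is bounded in $\tn\cdot_{X_0^*,3}$ by \eqref{BL2} and \eqref{pa}. We apply Proposition \ref{slip} once more.
\end{proof}

\subsection{Proof of Theorem \ref{lin}}

Let $(\phi',\sigma')$ and $(\phi'',\sigma'')$ correspond to $w'$ and $w''$. Put
\[
a=\|w'\|_3+d\|\na w''\|_3+\tn{\tilde f}_{Y_\Gamma^*,3},\qquad\K_0=a/d,\qquad\text{so that }\ \Gamma^{-\frac12}\K_0=\nu^{-\frac12}a.
\]

\textbf{Step 1. The force and the rough data.} With the boundary conditions of $\phi$ and $\sigma$, solve the damped equations
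\[
(D+\Gamma)\Delta\phi^1+i\al\na V\cdot\na\phi^1=F,\qquad(\M+\Gamma)\theta^1=h,\qquad(\phi^1,\theta^1)(0)=(\phi',\sigma').
\]
The transport term in the first equation is $i\al\dv(V\na\phi^1)$, which is skew-symmetric. Since $\Gamma\ge\nu^{1/3}$, the energy identities and \eqref{pa} give
\begin{equation}\label{damp}
\sup_t\big(\|\na\phi^1\|_2+\|\theta^1\|_3\big)+\tn{\na\phi^1}_{Y_\Gamma,2}+\tn{\theta^1}_{Y_\Gamma,3}\ls a.
\end{equation}
Let $G_1=F-(D\Delta+2i\al)\phi^1=\Gamma\Delta\phi^1-2i\al(y\phi^1_y+\phi^1)+i\al\na S\cdot\na\phi^1$. We use $\Gamma+\nu\ka^2\ge\nu\ka/d$, the bound $\|\gamma^{-1/2}(y\phi^1_y,\phi^1)\|\ls\Gamma^{-1/2}\|\na\phi^1\|$, and \eqref{pb}. They give
\begin{equation}\label{phi1}
\tn{\phi^1}_{Z,2}+\al\tn{\gamma^{-\frac12}\phi^1}_2+\tn{G_1}_{Y^*,2}+\nu^{-\frac12}\Gamma\tn{\theta^1}_3+\al^{\frac12}\tn{\theta^1}_3\ls\K_0.
\end{equation}

\textbf{Step 2. The smooth data for $\sigma$.} Let $\M\theta^0=0$ with $\theta^0(0)=\sigma''$, and put $\mathsf m=(y^2+M^2\mu^2)^{-1/6}$. Then $\M(\mathsf m\theta^0)=-\nu[\pa_y^2,\mathsf m]\theta^0$ has $Y^*$ norm $\ls M^{-1}\|\mathsf m\theta^0\|_Y$. Also $\||y|^{-1/3}g\|\ls\ka^{-2/3}\|\na g\|$. We fix $M$ large and apply Proposition \ref{slip}, with $2\lambda$ in place of $\lambda$, to $e^{\lambda t}\mathsf m\theta^0$. We then apply it to $\theta^0$ with $s=4$. This gives
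\begin{equation}\label{th0}
\Gamma^{\frac12}\tn{e^{\lambda t}\theta^0}_{11/3}+\sup_t\|\theta^0\|_4+\tn{\theta^0}_{Y,4}\ls\K_0.
\end{equation}
By \eqref{H2} and $\Gamma\ge\nu^{1/3}$,
\begin{equation}\label{th0b}
\al\tn{S_z\theta^0}_2\ls\ve\nu^{\frac23}\tn{e^{\lambda t}\theta^0}_3\ls\nu^{\frac12}\K_0.
\end{equation}
This is the only use of \eqref{H2}.

\textbf{Step 3. The good unknown.} Let $\M\zeta=2i\al\T\phi$ with zero initial and boundary values. We show that
\begin{equation}\label{Kb}
\K:=\K_0+\tn\phi_{Z,2}+\tn\zeta_{Y,3}\ls\K_0.
\end{equation}
Write $\sigma=\theta^0+\theta^1+y\zeta+\theta$. Then $\theta(0)=0$ and $\M\theta=2\nu\zeta_y-\B_1\phi+\Gamma\theta^1$. So $\tn{\M\theta}_3\ls\nu^{1/2}\K$, and Proposition \ref{slip} gives
\begin{equation}\label{th}
\al^{\frac12}\tn\theta_3\ls\K.
\end{equation}
For $y\zeta$ we only have $\tn{y\zeta}_3\ls\Gamma^{-1/2}\K\le\nu^{-1/6}\K$, so its contribution to \eqref{eqphi} has to be cancelled. Put $K=\pa_z\Pi S$ and $\phi^c=\frac12K\zeta$. This function vanishes to second order on the walls, and
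\[
(D\Delta+2i\al)\phi^c=2i\al\pa_y(Ky\zeta)+\Delta D\phi^c-2i\al\na S\cdot\na\phi^c-i\al\phi^c\Delta S.
\]
Hence $\varphi=\phi-\phi^1-\phi^c$ satisfies $\varphi(0)=\phi''$ and $(D\Delta+2i\al)\varphi=G$, where
\begin{align*}
G={}&G_1+\B_2\phi+2i\al\pa_y\big(S_z(\theta^0+\theta^1+\theta)\big)+2i\al\na S\cdot\na\phi^c+i\al\phi^c\Delta S\\
&+2i\al\pa_y\big((S_z-K)y\zeta\big)-\Delta D\phi^c.
\end{align*}
We claim that $\tn G_{Y^*,2}\ls\K_0+\ve\K$.

\emph{(a) The first line.} Only the modes $|n|\le\nu^{-1/4}$ occur in $K$, and $\|\zeta_{k'}\|_\infty\ls\nu^{-3/8}\|\zeta_{k'}\|_Y$. So \eqref{Kn} gives $\|\na(K_n\zeta_{k'})\|\ls\nu^{-1/2}\epsilon_n|n|^{1/2}\|\zeta_{k'}\|_Y$. By \eqref{conv} and \eqref{pa},
\begin{equation}\label{phic}
\tn{\phi^c}_{Z,2}+\al\tn{\gamma^{-\frac12}\phi^c}_2\ls\ve\K.
\end{equation}
The first line of $G$ is now controlled by \eqref{pa}, \eqref{pb}, \eqref{phi1}, \eqref{th0b} and \eqref{th}.

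\emph{(b) The term with $S_z-K$.} Expanding in sine series, we get
\[
\|S_n-\Pi S_n\|_\infty\ls\min(\nu^{\frac14},\jn^{-1})\jn^{\frac12}\epsilon_n\le\nu^{\frac16}\jn^{\frac16}\epsilon_n.
\]
The kernel $\al\jn^{7/6}\ka_*^2$ satisfies \eqref{conv} with $s=3$. Therefore
\[
\al\tn{(S_z-K)y\zeta}_2\ls\ve\nu^{\frac23}\tn{y\zeta}_3\ls\ve\nu^{\frac12}\K.
\]

\emph{(c) The last term.} We need $\tn{\na D\phi^c}_2\ls\ve\nu^{1/2}\K$, where
\begin{equation}\label{Dphic}
2D\phi^c=KD\zeta+\zeta(\pa_t-\nu\Delta)K-2\nu\na K\cdot\na\zeta.
\end{equation}
Since $D\zeta=2i\al\T(\phi-S_z\zeta)$, \eqref{pc} gives $\tn{\na D\zeta}_3\ls\al^{1/2}\K$. A second use of \eqref{pc} bounds the first term in \eqref{Dphic}.

For the second term, $\mathfrak h_n=\Pi(\pa_t-\nu\Delta)S_n$ satisfies $\|\mathfrak h_n\|\ls\nu^{5/8}\epsilon_n$. By Bernstein's inequality,
\[
\|\na(\mathfrak h_n\zeta_{k'})\|\ls\|\mathfrak h_n\|\big(\nu^{-\frac14}\|\zeta_{k'}\|_\infty+\nu^{-\frac18}\|\na\zeta_{k'}\|\big)\ls\epsilon_n\|\zeta_{k'}\|_Y.
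\]
The resulting kernel is $\jn\ka_*^2$.

For the third term we need $\zeta_{yy}$. Test the equation of $\zeta$ with $-\Lambda^4\zeta_{yy}$. As $\zeta$ and $D\zeta$ vanish on the walls,
\[
\nu\tn{\zeta_{yy}}_2^2\ls\big(\al\tn{y\zeta}_2+\lambda\tn{\zeta_y}_2+\al\tn{\pa_y(S\zeta)}_2+\tn{\pa_yD\zeta}_2\big)\tn{\zeta_y}_2\ls\nu^{-\frac23}\K^2.
\]
By Bernstein's inequality again,
\[
\nu\|\na(\na\Pi S_n\cdot\na\zeta_{k'})\|\ls\epsilon_n\big(\nu^{\frac58}\|\na\zeta_{k'}\|+\nu^{\frac78}\|\na^2\zeta_{k'}\|\big).
\]
The bracket has $\tn\cdot_2$ norm $\ls\K$, because $7/8>5/6$. The kernel $\jn\ka_*^2$ satisfies \eqref{conv} with $s=2$. This proves the claim.

We apply Proposition \ref{noslip} to $\varphi$. The part of $\zeta$ driven by $\phi^1+\phi^c$ is bounded by Proposition \ref{slip}, \eqref{phi1} and \eqref{phic}. We obtain $\K\ls\K_0+\ve\K$, which is \eqref{Kb}. In particular $\tn{\na\phi}_2\ls\al^{-1/2}\K_0\le\nu^{-1/3}a$.

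\textbf{Step 4. Estimates of $\sigma$.} The function $\sigma^*=y\zeta+\theta$ solves $\M\sigma^*=2i\al y\T\phi-\B_1\phi+\Gamma\theta^1$. By \eqref{Kb} and \eqref{th}, $\tn{\rho^{-2/3}\sigma^*}_3\ls\Gamma^{-1/2}\K_0$. By \eqref{elem} and Proposition \ref{slip} with $s=4$,
\[
\sup_t\|\sigma^*\|_4+\tn{\sigma^*}_{Y,4}\ls\K_0.
\]
We combine these with \eqref{damp} and \eqref{th0}, using $\ka^{2/3}\le\rho^{1/3}\ka+\rho^{-2/3}$ and $A^{-1}\le\min(1,\ka d)$. The result is
\begin{equation}\label{sig}
\tn\sigma_{11/3}\ls\Gamma^{-\frac12}\K_0,\qquad\sup_t\|A^{-1}\sigma\|_3+\nu^{\frac12}\tn{A^{-1}\na\sigma}_3\ls a.
\end{equation}

\textbf{Step 5. Energy estimate of $\phi$.} Let $e=\sup_t\|A^{-1}\na\phi\|_2+\nu^{1/2}\tn{A^{-1}\Delta\phi}_2$. Since $\Gamma^{1/2}A^{-1}\le\nu^{1/2}\ka$, we have $\tn{A^{-2}\na\phi}_{Y_\Gamma,2}\ls e$. Rewrite \eqref{eqphi} as
\[
\pa_t\Delta\phi-\nu\Delta^2\phi+i\al\dv(V\na\phi)+2i\al\phi=-2i\al y\phi_y+2i\al\pa_y(S_z\sigma)+G_2+F.
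\]
Here $G_2=\lambda\Delta\phi+i\al\na S\cdot\na\phi+\B_2\phi$ satisfies $\tn{G_2}_{H^{-1},2}\ls\nu^{1/2}\K_0=\Gamma^{1/2}a$. We test with $-\Lambda^4A^{-2}\phi$ and take the real part.

The terms $F$ and $G_2$ contribute $\ls ae$. On the left, the transport term leaves only the commutator of $S$ with $\Lambda^4A^{-2}$. If $\ka\ge\ka'$, the two values of this symbol differ by $\ls|n|\ka^3A_k^{-2}$. So the commutator contributes $\ls\nu^{1/2}\tn{\na\phi}_2\tn{A^{-2}\na\phi}_2\ls ae$. The term $2i\al y\phi_y$ contributes $\ls\tn{(\Lambda A)^{-1}\phi}_{Z,2}^2\ls a^2$.

By \eqref{pa} and \eqref{sig}, $\al\tn{S_z\sigma}_{8/3}\ls a$. Thus the remaining term contributes $\ls a\tn{A^{-2}\na\phi}_{4/3}$. This is $\ls a(a+e)$, because
\[
A^{-2}\ka^{-\frac23}\le d\ \text{ if }\ka\le\nu^{-\frac14},\qquad A^{-1}\ka^{-\frac23}\le\nu^{\frac12}\ka\ \text{ if }\ka\ge\nu^{-\frac14}.
\]
Hence $e\ls a$.

Finally, $\tn{\na\phi}_{8/3}\ls\nu^{-1/2}a$. For $\ka\le\mu^{-1}$ this follows from $\mu^{-2/3}\al^{-1/2}=\Gamma^{-1/2}$ and \eqref{Kb}. For $\ka\ge\mu^{-1}$ it follows from $A\ls\ka^{1/3}$ and $e\ls a$. Summing the squares over $k_1$ proves Theorem \ref{lin}.\qed

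\begin{remark}\label{rk:G}
If a source $G_0$ is added to \eqref{eqphi}, Steps 3 and 4 give \eqref{Kb} and the first bound in \eqref{sig} with $\K_0+\tn{G_0}_{X_0^*,2}$ in place of $\K_0$.
\end{remark}

\section{Nonlinear interaction}

Let $E=E_2+E_3$. The time weight of the output can always be placed on one of the two factors, so we omit it in the proofs.

\subsection{The velocity estimates in terms of the energy}

\begin{lemma}\label{low}
We have
\begin{gather}
\Big\|\sum_k\ka^{\frac54}\|v_k\|_\infty\Big\|_{L^2_t}\ls\nu^{-\frac23}E,\label{l1}\\
\Big\|\sum_k\al\|v_k\|\Big\|_{L^\infty_t}+\nu^{\frac12}\Big\|\sum_k\al\|\pa_yv_k\|\Big\|_{L^2_t}\ls\nu^{-\frac13}E,\label{l2}\\
\Big\|\sum_k\al\|w_{2,k}\|_\infty\Big\|_{L^2_t}\ls\nu^{-\frac13}E_3,\qquad\Big\|\sum_k\|b_{2,k}\|_\infty\Big\|_{L^\infty_t}\ls E_2.\label{l3}
\end{gather}
\end{lemma}

\begin{proof}
We use $\al|v_k|\le\ka|\tilde v_k|$, $A\ls\nu^{-1/3}$, and the Cauchy--Schwarz inequality in $k\in\mathbb Z^2$. Interpolating between the last two terms of $\mathcal E$ gives $\tn{\tilde v}_{L^\infty,10/3}\ls\nu^{-2/3}E$. This proves \eqref{l1}, since $10/3-9/4>1$. The bound \eqref{l2} is immediate. For \eqref{l3} we use, by incompressibility,
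\begin{equation}\label{v2}
\|v_{2,k}\|_\infty\ls\ka^{-\frac12}\|\na v_{2,k}\|\ls\ka^{\frac12}\|\tilde v_k\|.\qedhere
\end{equation}
\end{proof}

In a product we write $k=k'+k''$ with $\ka'\le\ka''$, and speak of the low and the high factor. Then $\ka\ls\ka''$, $\al\ls\al'\al''$ and $\al''\ls\al\al'$. Let $\beta_1=\al/\ka$ and $\beta_2=\beta_3=1$, so that $\tilde v_j=\beta_jv_j$. It follows that for $s\ge2$
\begin{equation}\label{tr}
\ka^s\beta_j(k)\ls\al'\ka''^s\beta_j(k''),\qquad\frac{\ka^s\beta_j(k)}{A_k}\ls\al'\frac{\ka''^s\beta_j(k'')}{A_{k''}}.
\end{equation}
The second inequality holds when $k_1,k_1''$ are both non-zero or both zero.

\subsection{Forcing of the non-zero modes}

\begin{lemma}\label{NLw}
For $f=-(v\cdot\na v)_{\ne}$,
\[
\tn{e^{\lambda t}\tilde f}_{Y_\Gamma^*,3}\ls\nu^{-\frac54}EE_3,\qquad\tn{e^{\lambda t}\tilde f}_{Y_\Gamma^*,2}\ls\nu^{-\frac76}EE_3.
\]
\end{lemma}

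\begin{proof}
We have $\|g\|_{Y_\Gamma^*}\ls\nu^{-1/2}(\ka A)^{-1}\|g\|$ and $\|\pa_yg\|_{Y_\Gamma^*}\le\nu^{-1/2}\|g\|$. In each product at least one factor is $w$.

\emph{The terms $\pa_x(v_1v_j)+\pa_z(v_3v_j)$.} We must bound $\nu^{-1/2}\ka^3A_k^{-1}\beta_i\beta_j\|(v_iv_j)_k\|$ for $i=1,3$. By \eqref{tr}, we can estimate the high factor by $\sup_t\|A^{-1}\tilde v\|_3$ and the low one by \eqref{l1}. This gives $\nu^{-7/6}EE_3$. If the high factor is $b$, we lose $A_{k''}\le\nu^{-1/12}$.

\emph{The terms $\pa_y(v_2v_j)$.} It suffices to bound $\nu^{-1/2}\ka^3\beta_j\|(v_2v_j)_k\|$. We distinguish the cases by the factor $v_2$.
\begin{itemize}
\item If it is $w_2$ and low, \eqref{l3} and $\sup_t\|\tilde v\|_3\ls\nu^{-1/3}E$ give the constant $\nu^{-7/6}$.
\item If it is $b_2$ and low, \eqref{l3} and $\tn{\tilde w}_3\le\nu^{-1/2}E_3$ give $\nu^{-1}$.
\item If it is $b_2$ and high, \eqref{l1} gives $\nu^{-7/6}A_{k''}\le\nu^{-5/4}$.
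\item If it is $w_2$ and high, we use $\ka''^3\|w_{2,k''}\|_\infty\ls\ka''^{5/2}\|\na w_{2,k''}\|$ and \eqref{l2}. This gives $\nu^{-7/6}\ka''^{1/2}$, which suffices for $\ka''\le\nu^{-1/6}$.
\end{itemize}
In the last case with $\ka''>\nu^{-1/6}$, write $\pa_y(w_2v_j)=v_j\pa_yw_2+w_2\pa_yv_j$. Since $\|\pa_yw_{2,k''}\|\ls\ka''\|\tilde w_{k''}\|$, the first term is like the horizontal ones. By \eqref{v2} and \eqref{tr}, the second has weighted norm
\[
\ls\nu^{-\frac12}\ka''^{\frac52}A_{k''}^{-1}\|\tilde w_{k''}\|\,\al'\|\pa_yv_{k'}\|.
\]
By \eqref{l2}, this gives the constant $\nu^{-1/2+1/12-5/6}=\nu^{-5/4}$.

At weight $2$ the factors $A_{k''}\le\ka''^{1/3}$ and $\ka''^{1/2}$ cost nothing, and the constant is $\nu^{-7/6}$.
\end{proof}

\subsection{Forcing of the zero modes}

\begin{lemma}\label{NLb}
We can write $e^{\nu t}\,\overline{v\cdot\na v}=g+g'$ with
\[
\int\|A^{-1}\tilde g\|_3\,dt+\nu^{-\frac12}\tn{A^{-1}\tilde g'}_{H^{-1},3}\ls\nu^{-\frac{29}{24}}E^2.
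\]
\end{lemma}

\begin{proof}
The two factors are both $b$ or both $w$. The second inequality in \eqref{tr} holds in the first case. It also holds in the second case if $\ka''\ge\nu^{-1/4}$, since then $A_{k''}\ls\nu^{-1/12}\al'^{1/3}$. We put these terms in $g'$, and \eqref{l1} gives $\nu^{-7/6}E^2$.

For the remaining terms $\ka''<\nu^{-1/4}$, and the output weight is $\ls\ka''^{8/3}\beta_j(k'')$. We put $\pa_z(w_3w_j)$ in $g$. It is bounded by $\tn{\tilde w}_{11/3}\nu^{-2/3}E\ls\nu^{-7/6}E^2$. We put $\pa_y(w_2w_j)$ in $g'$. As in the previous proof, the constant is $\nu^{-7/6}$ if $w_2$ is low, and $\nu^{-7/6}\ka''^{1/6}\le\nu^{-29/24}$ if $w_2$ is high.
\end{proof}

\section{Energy estimates for zero modes}\label{sec6}

\subsection{Estimate of $E_2$}

\begin{proposition}\label{E2}
We have $E_2\ls\|\bar u_0\|_3+\nu^{-\frac{29}{24}}E^2$.
\end{proposition}

\begin{proof}
We use the energy identity of \eqref{eqb} for each mode, separately for $b_1$ and $(b_2,b_3)$, together with Lemma \ref{NLb}. The weight $e^{\nu t}$ is allowed because $\|\pa_yb\|^2\ge\frac{\pi^2}4\|b\|^2$. The third term of $\mathcal E$ is bounded by the second, since $A\le\ka^{1/3}$.
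\end{proof}

\subsection{Estimate of $E_1$}

The bound $E_1\ls\nu^{-1}E_2$ would be too weak, because the rolls may be concentrated in thin layers. We use instead the smoothing of the Stokes semigroup. Let $\mathbb P$ be the Leray projection in $(y,z)$.

\begin{lemma}\label{stokes}
For vector fields $g(y)e^{inz}$ with $n\ne0$, and $\tau>0$,
\[
\|e^{-\tau\mathbb A}\mathbb Pg\|\ls\tau^{-\frac14}e^{-2\tau}\|g\|_{L^1},\qquad\|(e^{-\tau\mathbb A}\mathbb P\pa_yg)_2\|\ls\tau^{-\frac14}e^{-2\tau}|n|^{\frac12}\|g\|.
\]
\end{lemma}

\begin{proof}
We have $\mathbb A\ge\pi^2/4>2$. The first bound follows by duality from $\|u\|_\infty^2\ls\|u\|\|\mathbb A^{1/2}u\|$. By duality, the second follows from
\[
\|\mathbb A^{\frac12}e^{-\tau\mathbb A}\mathbb P(he_2)\|\ls\tau^{-\frac14}e^{-2\tau}|n|^{\frac12}\|h\|.
\]
This is clear if $\tau\ge n^{-2}$. Otherwise, write $\mathbb P(he_2)=\na^\perp\psi$ with $\psi\in H^1_0$ and $\|\Delta\psi\|=|n|\|h\|$. Then $|\psi'(\pm1)|\ls|n|^{1/2}\|h\|$. Choose $\psi^b$, equal near each wall to a multiple of $\ell\chi(\ell\tau^{-1/2})$ with a cutoff $\chi$, so that $\psi-\psi^b\in H^2_0$. The left side is then at most
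\[
\|\Delta(\psi-\psi^b)\|+\tau^{-\frac12}\|\na\psi^b\|\ls\tau^{-\frac14}|n|^{\frac12}\|h\|.\qedhere
\]
\end{proof}

\begin{proposition}\label{E1}
Let $E_2\le\nu^{9/8}$ and $J=\nu^{-1}\|\bar u_0\|_3+\nu^{-2}E^2$. Then $E_1\ls J$, and for $0\le j\le3/2$,
\begin{equation}\label{Sj}
\begin{gathered}
\|(-\Delta)^{\frac j2}S(t)\|_{8/3}\ls J\big((\nu t)^{\frac34-\frac j2}+\nu^{-\frac{13}{12}}E_2\big),\\
\|(\pa_t-\nu\Delta)S\|_{8/3}\ls E_2(1+\nu^{-\frac1{12}}J).
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Let $R_{il}=\overline{v_iv_l}$ for $i,l\in\{2,3\}$. By \eqref{v2} and Young's inequality,
\begin{equation}\label{R}
\mathcal R:=\sum_l\big(\|R_{3l}\|_{L^1,11/3}+\|R_{2l}\|_{19/6}\big)\ls\|\tilde v\|_{11/3}^2,\qquad\int e^{\nu t}\mathcal R\,dt\ls\nu^{-1}E^2.
\end{equation}
The mode $n=0$ of $b_2$ vanishes. With $\mathsf k(t)=(\nu t)^{-1/4}e^{-2\nu t}$, Lemma \ref{stokes} gives
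\[
\|b_2(t)\|_{8/3}\ls\mathsf k(t)\|\bar u_0\|_3+\int_0^t\mathsf k(t-t')\mathcal R(t')\,dt'.
\]
Next, we estimate $b_3S_z$ in $L^2\cdot L^\infty$, and $b_2S_y$ in $L^4\cdot L^4$ with $\|b_{2,k}\|_{L^4}\ls\ka^{1/4}\|\tilde b_k\|$. This gives
\[
\|b\cdot\na S\|_{8/3}\ls\|\tilde b\|_3\|(-\Delta)^{\frac34}S\|_{8/3}\ls\nu^{-\frac1{12}}e^{-2\nu t}E_2E_1.
\]
We insert these bounds in Duhamel's formula for \eqref{eqS}. We use $\|(-\Delta)^{j/2}e^{\nu t\Delta}\|\ls(\nu t)^{-j/2}e^{-2\nu t}$ and
\[
\int_0^t(\nu(t-t'))^{-\frac j2}(\nu t')^{-\frac14}dt'\ls\nu^{-1}(\nu t)^{\frac34-\frac j2}.
\]
For $j=3/2$ we get $E_1\ls J+\nu^{-13/12}E_2E_1$, hence $E_1\ls J$. Then \eqref{Sj} follows.
\end{proof}

\section{Nonlinear stability}

We prove Theorems \ref{thm1} and \ref{thm2}. Fix $\ve$ as in Theorem \ref{lin}, and let $\lambda=\ve\nu^{1/2}$. In both cases $u_{0,\ne}=w'+w''$ with
\[
\|w'\|_3+\nu^{\frac13}\|\na w''\|_3\ls\nu^{\frac13}\eta\le c_0\nu^{\frac54}.
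\]
In Theorem \ref{thm1} take $w'=0$. In Theorem \ref{thm2} split the spectrum of $\mathbb A$ at $\nu^{-2/3}$.

\subsection{Global well-posedness}

We have $\|u\otimes u\|_3\ls\|u\|_3\sum_k\|u_k\|_\infty\ls\|u\|_3^{3/2}\|\na u\|_3^{1/2}$. So there is a unique local solution with $\Lambda^3u\in C_tL^2\cap L^2_tH^1_0$. It continues as long as $\sum_k\|u_k\|_\infty$ stays in $L^2_t$.

Suppose that $E\le\ve_1\nu^{5/4}$ on $[0,T]$. Then $J\ls(c_0+\ve_1^2)\nu^{1/2}$. We have
\[
\|S\|_{L^\infty,3}\ls\|(-\Delta)^{\frac5{12}}S\|_{8/3},\qquad(\nu t)^{\frac13}\le\ve^{-\frac13}\nu^{\frac16}e^{\lambda t}.
\]
So Proposition \ref{E1}, with $j=5/6$, gives \eqref{H1}--\eqref{H2} if $c_0$ and $\ve_1$ are small. Theorem \ref{lin}, Lemma \ref{NLw} and Proposition \ref{E2} yield
\[
E_3\ls\nu^{\frac13}\eta+\ve_1E_3,\qquad E_2\ls\eta_0+\nu^{-\frac{29}{24}}E_3^2+\ve_1E_2.
\]
Therefore
\begin{equation}\label{final}
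E_3\ls\nu^{\frac13}\eta,\qquad E_2\ls\eta_0+\nu^{-\frac{13}{24}}\eta^2,\qquad E_1\ls\nu^{-1}\eta_0+\nu^{-\frac43}\eta^2.
\end{equation}
For $c_0\ll\ve_1$ this improves the assumption to $E\le\frac12\ve_1\nu^{5/4}$. The quantity $E$ is continuous in $T$. At $T=0$ it is $\ls c_0\nu^{5/4}$, because $A^{-1}\le\ka d$ on non-zero modes. Hence \eqref{final} holds as long as the solution exists. By \eqref{l1} and the bound for $E_1$, the solution is global.

\subsection{Global stability estimates}

The estimates \eqref{main1}--\eqref{main2} follow from \eqref{final}, since $|w_k|\le\ka|\tilde w_k|$ and $A\ls\nu^{-1/3}$.

Now let $u_0$ be as in Theorem \ref{thm1}. The field $v$ solves the Stokes system with force $-V\pa_xw-(w\cdot\na V)e_1-v\cdot\na v$. The $H^1$ energy estimate and \eqref{l1} give, for $Q=\sup_te^{\nu t}\|\na v\|_{5/4}$,
\[
Q\ls\|u_0\|_{H^4}+\nu^{-\frac12}\big(\nu^{-\frac12}E+\nu^{-\frac23}E(E_1+Q)\big).
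\]
So $Q\ls\nu^{1/4}$. Since $e^{\nu t}\|v\|_{5/4}\ls\nu^{11/12}$, we get $e^{\nu t}\|v\|_{L^\infty}\ls\nu^{7/12}$. Also $e^{\nu t}\|S\|_{L^\infty}\ls E_1\ls\nu^{1/2}$. This completes the proof.\qed

\begin{remark}\label{rk:frozen}
Every frozen profile $S(t_0)$ satisfies \eqref{H1}, since $\|\nu\Pi\Delta S\|_{8/3}\le\nu^{7/8}E_1$. By Theorem \ref{lin} with $w''=0$, the flow $(U+S(t_0))e_1$ is linearly stable. The proof of Theorem \ref{thm3} below applies to $U+S(t)$ as well as to $U+\bar u_1(t)$.
\end{remark}

\section{Instability of the streak above the threshold}

\subsection{An unstable eigenvalue}

The critical amplitude $\nu^{1/2}$ of the streak comes from the formal analysis in \cite{Cha}. The inviscid equation \eqref{ODE0} below is a long wave reduction of the type studied by Hocking \cite{Hoc}.

\begin{proposition}\label{unst}
There are an integer $m\ge1$ and $M_*>0$ with the following property. Let $\nu\to0$ along a sequence. Let $\Sigma^\nu(y,z)$ be real, even in $y$ and zero on the walls. Assume that $\Sigma^\nu\to\Sigma$ in the norm $\sum_n\jn\|\na\Sigma_n\|$, and that $\Sigma(0,z)=M\cos m(z-z_0)$ with $M\ge M_*$. Then for small $\nu$ the linearization around $(U+\nu^{1/2}\Sigma^\nu)e_1$ has an eigenvalue with $k_1=1$ and real part at least $\nu^{1/2}$.
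\end{proposition}

\begin{proof}
We take $z_0=0$, $g=\cos mz$, $\al=1$ and $S=\mu^2\Sigma^\nu$. We look for an eigenvalue $-i(1+M\mu^2c)$ with $\mathrm{Im}\,c>0$.

\textbf{Step 1. The inviscid equation.} Consider on $\mathbb T$
\begin{equation}\label{ODE0}
P''+\frac{3g'}{2(c-g)}P'-P=0.
\end{equation}
After rescaling $z$ by $m$ it reads $(IP')'=m^{-2}IP$, with $I=(c-\cos z)^{-3/2}$. Take the solution with $P(0)=0$ and $IP'(0)=1$. As $m\to\infty$, its value at $\pi$ tends to $\int_0^\pi(c-\cos z)^{3/2}dz$. For $c=ir$, $r>0$, this integral is
\[
2e^{\frac{3\pi i}4}\int_0^{\pi/2}(r^2+\cos^2z)^{\frac34}\cos\Big(\frac32\arctan\frac{\cos z}r\Big)dz.
\]
The last integral is negative for small $r$ and positive for large $r$, so it has a zero. By Hurwitz's theorem we can fix $m$ and $c$, $\mathrm{Im}\,c>0$, with $P(\pi)=0$. Odd reflection gives a periodic solution of \eqref{ODE0}.

The periodic problem has a holomorphic characteristic determinant, which does not vanish for large $|c|$. We fix a closed disc $\mathcal D\subset\{\mathrm{Im}\,c>0\}$ which contains a zero of it and has none on $\pa\mathcal D$.

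\textbf{Step 2. The inner problem.} For $c\in\mathcal D$ and $\xi\in\mathbb R$, let $\mathfrak a=\xi^2+c-g(z)$ and $\mathcal G=-i\mathfrak a-M^{-2}\pa_\xi^2$. Fix an even bump $\chi_0(\xi)\ge0$, so concentrated that $\int\chi_0\mathfrak a^{-2}d\xi\ne0$ for all $z$ and $c$. For a smooth function $h(z)$ consider
\begin{equation}\label{inner}
\left\{\begin{aligned}
&\mathcal GW_1-2\xi\Phi+g'W_3+iP=\chi_0h,\qquad\mathcal GW_3+P'=0,\\
&iW_1+\Phi_\xi+\pa_zW_3=0,\qquad P=P(z).
\end{aligned}\right.
\end{equation}
We require that $W_3\in H^1$, that $\Phi$ is odd in $\xi$, and that $\Phi_\xi,\langle\xi\rangle\Phi_{\xi\xi},\Phi_{\xi\xi\xi}\in L^2$. Eliminating $W_1$ gives
\begin{equation}\label{third}
\mathcal G\Phi_\xi+2i\xi\Phi-2ig'W_3+i\chi_0h=P''-P.
\end{equation}

Fix $z$. As $\mathrm{Im}\,c>0$, the operator $\mathcal G$ is coercive. So $W_3=-P'\mathcal G^{-1}1$, and $\mathcal G^{-1}1=i/\mathfrak a+O(M^{-1})$ in $H^1(\mathbb R)$. Differentiating \eqref{third} gives
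\[
\mathcal G\Phi_{\xi\xi}+2i\Phi=\pa_\xi(2ig'W_3-i\chi_0h).
\]
When tested with $\Phi_{\xi\xi}$, this equation is coercive in our class; the term $2i\Phi$ is defined by Hardy's inequality. Hence $\Phi$ depends linearly on $(P'(z),h(z))$ and holomorphically on $c-g(z)$. Moreover $\|\Phi_\xi\|\le C(|P'|+|h|)$, uniformly in $M$.

Now integrate \eqref{third} against $\mathfrak a^{-2}$. We use $-i\mathfrak a\Phi_\xi+2i\xi\Phi=-i\mathfrak a^2(\Phi/\mathfrak a)_\xi$ and $\int\mathfrak a^{-3}=\frac3{4(c-g)}\int\mathfrak a^{-2}$. We obtain
\begin{equation}\label{ODE}
P''+\Big(\frac{3g'}{2(c-g)}+O(M^{-1})\Big)P'-P=\Big(i\frac{\int\chi_0\mathfrak a^{-2}}{\int\mathfrak a^{-2}}+O(M^{-1})\Big)h,
\end{equation}
with coefficients smooth in $z$ and holomorphic in $c$. Take $M_*$ large and $M\ge M_*$. By Hurwitz's theorem, the left side of \eqref{ODE} has no periodic kernel on $\pa\mathcal D$, and it has one at some $c_*\in\mathcal D$. The coefficient of $h$ does not vanish. Consequently:
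\begin{itemize}
\item[(A)] if $c\in\pa\mathcal D$ and $h=0$, then every solution of \eqref{inner} has $W_3=0$;
\item[(B)] by the Fredholm alternative, for some $h$ the system \eqref{inner} has no solution at $c=c_*$.
\end{itemize}
We also arrange that $M_*\,\mathrm{Im}\,c\ge1$ on $\mathcal D$.

\textbf{Step 3. An a priori bound.} From now on, constants may depend on $M$, $\Sigma$ and $h$. Let $l=M^{1/2}\mu$ and $c\in\mathcal D$. Let $w$ solve \eqref{eqw} with $\pa_t$ replaced by $-i(1+M\mu^2c)$, with $f=l^{3/2}\chi_0(y/l)h(z)e_1$, and with $\phi$ odd. Then \eqref{eqphi}--\eqref{eqsig} hold with
\[
D=-i(y^2+M\mu^2c-S)-\nu\Delta.
\]
Put $|q|_*=\|\rho q\|_0+\mu^2\|\na q\|_0$. Taking real and imaginary parts, we find for $\psi=\Delta^{-1}q$
\begin{equation}\label{coer}
|q|_*^2\ls|\langle Dq,q\rangle|,\qquad|q|_*^2+\|\na\psi\|_0^2\ls|\langle Dq+2i\psi,q\rangle|.
\end{equation}
Split $\phi=\psi+\varphi^b$ by Lemma \ref{BL}, with $q=\Delta\psi$, and set
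\[
\mathcal Q=|q|_*+\|\na\psi\|_0\gtrsim\|q\|_{X_1,0},\qquad\mathcal W=\|\mu\rho^{-1}w_3\|_0.
\]

Let $D\zeta=2i\T\phi$. Hardy's inequality gives $\|\rho^{-1}\phi\|_0\ls\mathcal Q$. We apply the first inequality in \eqref{coer} to $\zeta$, $\zeta_z$ and $\zeta_y$; the last is allowed because $\zeta_{yy}=0$ on the walls. We get $|\zeta|_*+|\zeta_z|_*+\mu|\zeta_y|_*\ls\mathcal Q$. The function $\theta=\sigma-y\zeta$ solves
\[
D\theta=2\nu\zeta_y-i[S,\T]\phi_y-i\T(2S_zw_3+S_y\phi-f_1).
\]
Thus $|\theta|_*+|\theta_z|_*\ls\mu(\mathcal Q+\mathcal W+1)$. Therefore $w_3^*=y\zeta+\theta+\T\psi_y$ satisfies
\begin{equation}\label{w3}
\|w_3^*\|_1+\mu\|\pa_yw_3^*\|_0\ls\mathcal Q+\mathcal W+1,\qquad\|w_3-w_3^*\|_1\ls d^{\frac14}\mathcal Q.
\end{equation}

We now test with $q$ the equation
\[
Dq+2i\psi=2i\pa_y(S_zw_3)+i(S_{yy}-S_{zz})\phi-2iS_z\phi_z-i\pa_yf_1-(Dq^b+2i\varphi^b).
\]
The force contributes $O(\mathcal Q)$. The last term contributes $o(\mathcal Q^2)$, by Lemma \ref{BL} and the bound $\|Sq^b\|_{Y^*,0}\ls d\|\ell^{1/2}q^b\|_0$. So do the terms with $S_{zz}\phi$, $S_z\phi_z$ and $w_3-w_3^*$.

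The term $S_{yy}\phi$ contributes $\ls\sum_n\|\na\Sigma_n^\nu\|\,\mathcal Q^2$. If $\Sigma^\nu$ is replaced by a fixed smooth function, it contributes $O(\mu)\mathcal Q^2$. Since $\Sigma^\nu$ converges, this term is also $o(\mathcal Q^2)$.

Finally, split $S_zw_3^*$ by a cutoff at $|y|\sim R\mu$. In the inner part we move $\pa_y$ onto $q$. In the outer part we use \eqref{w3} and $\rho\gtrsim R\mu$. Altogether
\[
\mathcal Q\ls1+R\mathcal W+(R^{-1}+o(1))(\mathcal Q+\mathcal W+1).
\]
Taking $R$ large gives $\mathcal Q\ls\mathcal W+1$.

\textbf{Step 4. Passing to the limit.} Put $y=l\xi$ and $(w_1,w_3,\phi,p)=(l^{-1/2}W_1,l^{-1/2}W_3,l^{1/2}\Phi,l^{3/2}P)$. Divide the solution by $\mathcal W+1$. By Step 3, along a subsequence $c$ converges and the rescaled functions converge in distributions. The limit solves \eqref{inner}, in the class of Step 2, with $h$ multiplied by $\lim(\mathcal W+1)^{-1}$. By \eqref{w3}, $\langle\xi\rangle^{-1}W_3$ converges strongly in $L^2$.

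Suppose that along a subsequence there is no eigenvalue with $c\in\mathcal D$. The resolvent is compact, so $w$ exists, has the required parity, and is holomorphic on $\mathcal D$. If $\max_{\pa\mathcal D}\mathcal W$ were unbounded, the limit would contradict (A). By the maximum principle, $\mathcal W$ is then bounded at $c_*$. The limit contradicts (B).
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

Fix $m$ and $M_*$ as in Proposition \ref{unst}. Let $G$ be the Dirichlet Green function of $m^2-\pa_y^2$ with pole at $0$. Let $\Psi\in H^2_0$ solve $(m^2-\pa_y^2)^2\Psi=yG$. Then $\Psi'$ is even and not identically zero. Choose a real even function $a_0\in C_c^\infty(\{0<|y|<1\})$, $a_0\ne0$, such that $\Psi'$ has a fixed strict sign on its support.

\textbf{Step 1. The data.} Let $N\ge m$, and let $k$ be $(N,N)$ or $(N,N+m)$. Put $t_0=0$ for the first family and $t_0=\Gamma^{-1}$ for the second. With $\tau=t-t_0$, define
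\[
\mathsf e=a_0(y)\exp\big(-i\al U\tau-\tfrac43\nu\al^2y^2\tau^3\big).
\]
For the first family set $\sigma^a=\mathsf e$ and $\phi^a=0$. For the second take the Orr wave
\[
\sigma^a=\Big(\frac12+\frac1\pi\arctan\frac{2\al|y|\tau}\ka\Big)\mathsf e,\qquad\phi^a=-\frac{\ka^3\operatorname{sgn}y}{\pi k_3}\,\frac{\mathsf e}{\ka^2+4\al^2y^2\tau^2}.
\]
Let $w^{(k)}$ be the exact solution of \eqref{eqw}, with $S=0$ and $f=0$, whose initial value corresponds to $(\phi^a,\sigma^a)$ at $t=0$. We define
\[
w^L=M_0\nu^{\frac{11}{12}}\,\mathrm{Re}\sum_kw^{(k)}e^{i(k_1x+k_3z)},\qquad u_0^\nu=w^L(0),
\]
where $N$ and $M_0$ will be fixed independently of $\nu$. In the second family $w^{(k)}(0)=O(\nu^{1/3})$, and each $y$ derivative costs $\nu^{-1/3}$. So the bounds in Theorem \ref{thm3} hold. The data are symmetric under $y\to-y$, hence $\bar u_1$ is even.

Insert $(\phi^a,\sigma^a)$ in \eqref{eqphi}--\eqref{eqsig} with $S=0$ and $\lambda=0$. Both equations have viscous errors which are $O(\nu\langle\tau\rangle)$ and decay rapidly for $\tau\gg\nu^{-1/3}$. Their $L^2L^2$ norm is $O(\nu^{1/2})$ for fixed $N$. The only other error occurs in \eqref{eqphi}. It has the form $e^{-i\al U\tau}G_0$, with $G_0$ supported in $\operatorname{supp}a_0$ and $|G_0|+|\pa_yG_0|\le CN\langle\tau\rangle^{-2}$. Its $L^2X_0^*$ norm is at most $CN$, with $C$ independent of $N$.

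We apply Remark \ref{rk:G} to the errors in \eqref{eqphi}, and Proposition \ref{slip} to the error in \eqref{eqsig}. As $\nu\to0$, we get
\begin{equation}\label{wkb}
\|w_3^{(k)}-\mathsf e1_{\tau>0}\|_{L^2L^2}\le\Gamma^{-\frac12}\big(CN^{-\frac23}+o(1)\big).
\end{equation}

\textbf{Step 2. The streak of the linear wave.} Let $R^L_{il}=\overline{w^L_iw^L_l}$. Let $(b_2^L,b_3^L)$ solve the Stokes system with force $-\dv R^L$, and let $(\pa_t-\nu\Delta)S^L=2yb^L_2$, all with zero data. Only the modes $n=\pm m$ occur in $S^L$. By Theorem \ref{lin} and the proof of Proposition \ref{E1},
\begin{equation}\label{SLup}
|S^L_m(t,0)|\le C_NM_0^2\nu^{\frac12}e^{-\nu t}.
\end{equation}
Integrate the two equations over $t>0$ and test them with $\Psi$ and $G$. This gives
\[
\nu^2\int_0^\infty S^L_m(t,0)\,dt=-2m^2\iint\Psi'R^L_{33,m}\,dy\,dt+O\big(\tn{w^L_2}_0\tn{w^L}_0\big).
\]
The last term is $O(\nu^{5/3})$ by Theorem \ref{lin}. By \eqref{wkb}, for an absolute constant $c_3>0$,
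\[
\iint\Psi'R^L_{33,m}=\frac{M_0^2\nu^{11/6}}{2\Gamma}\Big(c_3\int\Psi'a_0^2|y|^{-\frac23}dy+O(N^{-\frac23})+o(1)\Big).
\]
We fix $N$ so that the bracket stays away from zero. Then $\nu|\int S^L_m(t,0)dt|\gtrsim M_0^2\nu^{1/2}$. Together with \eqref{SLup}, this gives a constant $c_4>0$, independent of $M_0$, and a set $\mathcal I_\nu$ of times such that
\begin{equation}\label{SLlow}
|\mathcal I_\nu|\ge c_4\nu^{-1},\qquad|S^L_m(t,0)|\ge c_4M_0^2\nu^{\frac12}\quad\text{for }t\in\mathcal I_\nu.
\end{equation}
We fix $M_0$ with $c_4M_0^2\ge M_*$.

\textbf{Step 3. The nonlinear solution.} Suppose that along a sequence $\nu\to0$ the solution is global and $E_3\le C_*\nu^{5/4}$. Constants may now depend on $C_*$. Proposition \ref{E2} and continuity give $E_2\ls\nu^{31/24}$. Proposition \ref{E1}, with $j=2/3$ and $j=1$, gives
\[
E_1\ls\nu^{\frac12},\qquad\|S\|_{L^\infty,8/3}\ls\nu^{\frac{17}{24}}e^{\lambda t},\qquad\|\na S\|_{8/3}\ls\nu^{\frac58}e^{\lambda t}.
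\]
The difference $w-w^L$ solves \eqref{eqw} around $U$, with zero data and force $f-S\pa_xw-(w_3S_z+w_2S_y)e_1$. By Lemma \ref{NLw}, this force, with the weights $\beta_j$, has $\tn\cdot_{Y_\Gamma^*,2}$ norm
\[
\ls\big(\nu^{-\frac76}E+\nu^{-\frac16+\frac{17}{24}-\frac12}+\nu^{-\frac16+\frac58-\frac13}\big)E_3=o(\nu^{\frac54}).
\]
We apply Theorem \ref{lin}, with $S=0$ and $\lambda=0$, to $\Lambda^{-1}(w-w^L)$. With the bound for $E_2$ we get $\tn{\tilde v-\tilde w^L}_{8/3}=o(\nu^{3/4})$. The proof of Proposition \ref{E1}, applied to $R-R^L$ at a fixed $n$, now shows that
\[
\sup_t\|S_n-S_n^L\|_\infty=o(\nu^{\frac12}).
\]

Since $\nu^{1/2}\tn{\na b_1}_{5/3}\ls E_2$, there is $t_\nu\in\mathcal I_\nu$ with $\|\na b_1(t_\nu)\|_{5/3}\ls E_2=o(\nu^{1/2})$. Let $\Sigma^\nu=\nu^{-1/2}\bar u_1(t_\nu)$. By the bound for $E_1$, every subsequence has a further subsequence which converges in the norm of Proposition \ref{unst}. The limit contains only the modes $\pm m$. By \eqref{SLlow}, its amplitude at $y=0$ is at least $M_*$. Proposition \ref{unst} completes the proof.\qed

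\end{document}
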